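\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Qp{\mathbb{Q}_p}
\def\Fp{\mathbb{F}_p}
\def\ZA{\mathbb{Z}\langle A\rangle}
\def\NA{\mathbb{N}\langle A\rangle}
\def\Y{\mathcal{Y}}
\def\m{\mathfrak{m}}
\def\Card{{\rm Card}}

\begin{document}

\title[The factorization conjecture fails]{Sch\"utzenberger's factorization conjecture fails on two letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Sch\"utzenberger's factorization conjecture: over every finite alphabet with at least two letters, some finite maximal code is not factorizing. We also show that Shor's code is contained in no finite maximal code.
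\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite alphabet and $A^*$ be the set of words over $A$, the empty word being denoted by $1$. A set $X$ of non-empty words is a {\em code} if every element of the submonoid $X^*$ generated by $X$ is a product of words of $X$ in only one way. A code is {\em maximal} if no other code over $A$ contains it. A finite code $X$ is said to be {\em factorizing} if there are finite sets $P,S\subset A^*$ such that every word can be written uniquely as $sxp$ with $s\in S$, $x\in X^*$ and $p\in P$. If each set of words is identified with the formal sum of its elements, this condition reads $A^*=SX^*P$, or equivalently
\begin{equation}\label{fact}
X-1=P(A-1)S
\end{equation}
in the ring $\ZA$ of non-commutative polynomials.

Factorizing codes are maximal. The converse is the factorization conjecture, which goes back to the work of Sch\"utzenberger in the 1960s (see \cite{Sch} and \cite[Chapter 14]{BPR}): {\em every finite maximal code is factorizing.} Our main result is that this is false.

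\begin{thm}\label{mainthm}
Over every finite alphabet with at least two letters, there exists a finite maximal code which is not factorizing.
\end{thm}

The code is given explicitly in (\ref{defX}). Over two letters it has $463$ words, of length at most $24$.

The strongest general result in the direction of the conjecture is due to Reutenauer. Theorem \ref{mainthm} shows that negative coefficients cannot be avoided in it.

\begin{thm}[\cite{Reu}]\label{Reutenauer}
For every finite maximal code $X$, there exist polynomials $P,S\in\ZA$ satisfying {\rm(\ref{fact})}.
\end{thm}

For codes over $\{a,b\}$, the conjecture was proved when each word contains the letter $b$ at most once by Restivo \cite{Res}, at most twice by De Felice and Reutenauer \cite{DR}, and at most three times by De Felice \cite{DF93}. More recent work of Zhang and Shum \cite{ZS}, De Felice \cite{DF22} and Cordero \cite{Cor23} relates it to factorizations of cyclic groups.

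A factorizing code has at most $k$ words $a^iba^j$ of length at most $k$. Perrin and Sch\"utzenberger \cite{PS} conjectured this inequality for all codes (the triangle conjecture), and Shor \cite{Shor} refuted it with the code
\begin{equation}\label{shorcode}
b\{1,a,a^7,a^{13},a^{14}\}\ \cup\ \{a^3,a^8\}b\{1,a^2,a^4,a^6\}\ \cup\ a^{11}b\{1,a,a^2\}.
\end{equation}
Any finite maximal code containing (\ref{shorcode}) would have been a counterexample to the factorization conjecture. To our knowledge, the existence of such a code has remained undecided since then (see \cite{BPR,Cor19}). Our second result settles this question.

\begin{thm}\label{shorthm}
No finite maximal code contains the five words $b$, $ba$, $ba^7$, $a^3b$, $a^8b$. In particular, Shor's code is contained in no finite maximal code.
\end{thm}

Our starting point for Theorem \ref{shorthm} is the proof of Fuglede's conjecture in $\Qp$ by Fan, Fan, Liao and Shi \cite{FFLS}. They write a tiling as a convolution equation
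\begin{equation}\label{EQ}
\mu_E*f=1,
\end{equation}
where $\mu_E$ is the counting measure of a discrete set $E$. The zeros of $\widehat{\mu_E}$ are invariant under multiplication by units, and from this they deduce that a tile is compact open up to a null set, hence $p$-homogeneous. An equation resembling (\ref{EQ}) also appears in the proof of our main result.

For Theorem \ref{mainthm}, we let words act as affine contractions of the $q$-adic integers, where $q=\Card(A)$. If a set $\Omega$ solves the equation
\begin{equation}\label{EQS}
S*1_\Omega=1,
\end{equation}
then (\ref{fact}) implies that $\Omega$ is tiled by its own copies $x\Omega$, $x\in X$. So we choose $S$ first, solve (\ref{EQS}), and obtain the code from a self-similar tiling of the solution. In contrast with the case of translations, $\Omega$ need not be compact open. This leaves room for a set $S$ which tiles the infinite words but cannot tile the finite ones.

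For Theorem \ref{shorthm}, we study (\ref{EQ}) on a finite cyclic group. There the invariance of the zeros under units yields the first level of $p$-homogeneity on all cosets of the $p$-Sylow subgroup at once. For $p=2$ this is incompatible with Shor's code.

Section 2 collects the facts we need on codes, on the action of words on $q$-adic integers and on factorizations of cyclic groups. The equation (\ref{EQS}) is solved in Section 3, and the code is constructed in Section 4. Section 5 completes the proof of Theorem \ref{mainthm}. Theorem \ref{shorthm} is proved in Section 6, which is independent of Sections 3--5. We end with some remarks, including what remains open.

\section{Preliminaries}

Throughout the paper, $A$ is an alphabet of $q\ge2$ letters, two of which are $a$ and $b$.

\subsection{Polynomials and codes}
We use the following notation.

\medskip
\noindent{\bf Notation}:
\begin{itemize}
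\item $(U,w)$ is the coefficient of the word $w$ in a polynomial or formal series $U$. The {\em words of $U$} are those with $(U,w)\ne0$.
\item $\NA$ is the set of polynomials with non-negative integer coefficients.
\item $|w|$ is the length of $w$, and $\deg U$ is the largest length of a word of $U$. For non-zero polynomials, $\deg UV=\deg U+\deg V$.
\item $U^*:=\sum_{k\ge0}U^k=(1-U)^{-1}$ when $(U,1)=0$.
\end{itemize}
\medskip

If $X$ is a code, the series $X^*$ is the sum of the words of the submonoid $X^*$, so the two uses of the star agree. A series with constant term $1$ is invertible. Hence, if $(X,1)=0$ and $(P,1)=(S,1)=1$, taking inverses gives
\begin{equation}\label{inverse}
1-X=P(1-A)S\quad\Longleftrightarrow\quad A^*=SX^*P.
\end{equation}

We need two classical facts. The first is the Kraft--McMillan inequality and the second is due to Sch\"utzenberger.

\begin{prop}[\cite{BPR}, Chapter 2]\label{classical}
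Let $X$ be a code over $A$.\\
\indent{\rm(1)} We have $\sum_{x\in X}q^{-|x|}\le1$.\\
\indent{\rm(2)} If $X$ is maximal, then every word over $A$ is a factor of a word of $X^*$.
\end{prop}

\subsection{Words as contractions of $\Z_q$}
Identify the letters with the digits $0,1,\dots,q-1$, and an infinite word $\omega=\omega_0\omega_1\cdots$ with the $q$-adic integer $\sum_k\omega_kq^k\in\Z_q$. A word $w=c_0\cdots c_{k-1}$ acts on $\Z_q$ by concatenation, which is the affine map
$$
\omega\mapsto w\omega=c_0+c_1q+\cdots+c_{k-1}q^{k-1}+q^k\omega .
$$
The Haar probability measure $\m$ satisfies $\m(w\Omega)=q^{-|w|}\m(\Omega)$ for every Borel set $\Omega$.

To avoid null sets, we work on the set $\Y$ of infinite words in which $b^5$ occurs infinitely often. It has full measure, and $w\omega\in\Y$ if and only if $\omega\in\Y$. For $U\in\ZA$ and $f:\Y\to\Z$, define the convolution
$$
(U*f)(\omega):=\sum_{\omega=w\omega'}(U,w)\,f(\omega'),
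$$
where the sum is over the prefixes $w$ of $\omega$. Then
\begin{equation}\label{rules}
(UV)*f=U*(V*f),\qquad w*1_\Omega=1_{w\Omega},\qquad A*1=1,
\end{equation}
where $1$ in the last identity is the constant function.

\begin{lem}\label{selfsimilar}
Let $X\in\NA$ with $(X,1)=0$. Suppose that $X*1_\Omega=1_\Omega$ for some Borel set $\Omega\subset\Y$ with $\m(\Omega)>0$. Then the coefficients of $X$ are $0$ or $1$, and $X$ is a finite maximal code.
\end{lem}

\begin{proof}
We have $\sum_x(X,x)1_{x\Omega}=1_\Omega$. So no coefficient exceeds $1$, and the sets $x\Omega$, $x\in X$, form a partition of $\Omega$. Suppose that $w=x_1\cdots x_k=y_1\cdots y_l$ with $k,l\ge1$ and all factors in $X$. The non-empty set $w\Omega$ lies in both $x_1\Omega$ and $y_1\Omega$, so $x_1=y_1$. Cancelling this factor and repeating, we see that $X$ is a code. Integration gives $\sum_{x\in X}q^{-|x|}=1$. By Proposition \ref{classical} (1), $X$ is maximal.
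\end{proof}

\subsection{Zeros of the factors of a cyclic group}
Let $I,J$ be finite sets of non-negative integers. We write $I\oplus J=\Z/n\Z$ if $(i,j)\mapsto i+j \bmod n$ is a bijection from $I\times J$ onto $\Z/n\Z$. This is the equation $\mu_I*\mu_J=1$ on $\Z/n\Z$. Put $I(z)=\sum_{i\in I}z^i$. By Fourier inversion, the equation is equivalent to
\begin{equation}\label{fourier}
I(1)J(1)=n,\qquad I(\zeta)J(\zeta)=0\quad\text{whenever }\zeta^n=1,\ \zeta\ne1.
\end{equation}

The next lemma is well known (see \cite{Sands,CM}). Its two parts correspond to the invariance of zeros and to the counting of zeros in \cite{FFLS}.

\begin{lem}\label{zeros}
Suppose that $I\oplus J=\Z/n\Z$.\\
\indent{\rm(1)} If $r\ge1$ is prime to $n$, then $I\oplus rJ=\Z/n\Z$.\\
\indent{\rm(2)} If $p$ is a prime factor of $n$, then $I$ and $J$ are not both equidistributed modulo $p$.
\end{lem}

\begin{proof}
(1) If $\zeta^n=1$, then $\zeta$ and $\zeta^r$ are Galois conjugate. So $J(\zeta)=0$ if and only if $J(\zeta^r)=0$, and (\ref{fourier}) holds for $I$ and $rJ$.

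(2) Let $p^\nu$ be the largest power of $p$ dividing $n$. By (\ref{fourier}), the cyclotomic polynomials $\Phi_p,\Phi_{p^2},\dots,\Phi_{p^\nu}$ divide $I(z)J(z)$. If both sets were equidistributed modulo $p$, then $\Phi_p$ would divide both $I(z)$ and $J(z)$. Thus $\Phi_p^2\Phi_{p^2}\cdots\Phi_{p^\nu}$ would divide $I(z)J(z)$ in $\Z[z]$. Taking $z=1$, we would get $p^{\nu+1}\mid n$.
\end{proof}

\section{Study of the equation $S*f=1$}

We now fix the set $S$. Let
$$
t:=aba,\qquad u:=abb,
$$
and define three elements of $\NA$ by
\begin{equation}\label{defS}
S_1:=1+Aa(1+t)+t+tu,\qquad G:=AS_1,\qquad S:=S_1+uG.
\end{equation}
Their degrees are $6$, $7$ and $10$. We also put
$$
D:=S-1=Aa(1+t)+t(1+u)+uG .
$$

Let $C:=A^2+ab(A-1)$. This is the set of words of length two in which $ab$ has been replaced by its $q$ extensions of length three. Every infinite word has exactly one prefix in $C$. We write
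\begin{equation}\label{defC}
C=Aa+t+u+bb+B,
\end{equation}
where $B$ is the set of the remaining words of $C$. It is empty when $q=2$.

\begin{thm}\label{tile}
There exists a Borel set $\Omega\subset\Y$ with $\m(\Omega)>0$ such that $S*1_\Omega=1$.
\end{thm}

We find an integer-valued solution in \S\ref{existence}, and show in \S\ref{indicator} that it is an indicator function.

\subsection{Existence of a solution}\label{existence}
The words of $D$ are those of
$$
Aa,\quad Aat,\quad t,\quad tu,\quad uA,\quad uAAa,\quad uAAat,\quad uAt,\quad uAtu .
$$
Each of them contains the letter $a$, begins with at most one $b$, ends with at most three $b$'s, and has no factor $b^5$. So no product of words of $D$ has a factor $b^5$. For $\omega\in\Y$, there is therefore a largest integer $k=k(\omega)\ge0$ such that $\omega$ begins with a product of $k$ words of $D$. If $\omega=s\omega'$ for a word $s$ of $D$, then $k(\omega')<k(\omega)$.

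It follows that the sum
$$
f:=\sum_{k\ge0}(-D)^k*1
$$
has finitely many non-zero terms at each point of $\Y$. It defines a Borel function $f:\Y\to\Z$ with $f+D*f=1$, that is, $S*f=1$.

Put $g:=G*f$. According to the prefix of $\omega$ in $C$, the equation $f=1-D*f$ reads
\begin{equation}\label{recursion}
f(\omega)=
\begin{cases}
1 &\text{if $\omega$ begins with $bb$ or a word of $B$},\\
1-g(\omega') &\text{if }\omega=u\omega',\\
1-f(\omega')-(u*f)(\omega') &\text{if }\omega=t\omega',\\
1-f(\omega')-(t*f)(\omega') &\text{if }\omega=ca\omega',\ c\in A.
\end{cases}
\end{equation}

\subsection{The solution is an indicator function}\label{indicator}

\begin{lem}\label{lemg}
The function $g$ takes only the values $0$ and $1$. If $g(\omega)=0$, then $f(\omega)=0$.
\end{lem}

\begin{proof}
We have $AS=G+AuG$ and $(AS)*f=A*1=1$. Hence $g+(Au)*g=1$. This means that $g(\omega)=1-g(\omega')$ if $\omega=cu\omega'$ with $c\in A$, and that $g(\omega)=1$ otherwise. A product of words of $Au$ has no factor $b^5$, so this recursion stops at every point of $\Y$. The first assertion follows.

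If $g(\omega)=0$, then $\omega=cu\omega'=ca\,(bb\omega')$. We have $f(bb\omega')=1$ and $(t*f)(bb\omega')=0$. The last line of (\ref{recursion}) gives $f(\omega)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tile}]
We show that $f(\omega)\in\{0,1\}$ by induction on $k(\omega)$. The first case of (\ref{recursion}) is clear and includes all $\omega$ with $k(\omega)=0$. The second case follows from Lemma \ref{lemg}.

Suppose that $\omega=t\omega'$. If $\omega'$ does not begin with $u$, then $f(\omega)=1-f(\omega')$ and the induction hypothesis applies. If $\omega'=u\omega''$, then $f(\omega')=1-g(\omega'')$, so that
$$
f(\omega)=g(\omega'')-f(\omega'').
$$
Here $f(\omega'')\in\{0,1\}$ by induction, and the difference is $0$ or $1$ by Lemma \ref{lemg}.

Suppose that $\omega=ca\omega'$. If $\omega'$ does not begin with $t$, then again $f(\omega)=1-f(\omega')$. If $\omega'=t\omega''$, the third line of (\ref{recursion}) gives
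$$
f(\omega)=1-f(t\omega'')-f(\omega'')=(u*f)(\omega'').
$$
This is $0$ unless $\omega''=u\omega'''$, in which case it equals $f(\omega''')$. Since then $\omega=(ca)(tu)\omega'''$, the induction hypothesis applies to $\omega'''$.

Thus $f=1_\Omega$ for a Borel set $\Omega$. It contains $bb\Y$, so $\m(\Omega)>0$.
\end{proof}

Since $\sum_s(S,s)1_{s\Omega}=1$, the coefficients of $S$ are $0$ or $1$. So we may regard $S$ as a set.

\section{The tile $\Omega$ is self-similar}

For $U,V\in\ZA$, we write $U\equiv V$ if $U-V$ belongs to the left ideal $\ZA(A-1)S$. Such congruences can be added, and multiplied on the left by any polynomial. By (\ref{rules}) and Theorem \ref{tile},
\begin{equation}\label{congr}
U\equiv V\quad\Longrightarrow\quad U*1_\Omega=V*1_\Omega .
\end{equation}
In view of Lemma \ref{selfsimilar}, we look for $X\in\NA$ without constant term such that $X\equiv1$.

Define successively
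\begin{align*}
B'&:=(A-a)+a(A-b)+ab(A-b),\\
D'&:=S-1-t=Aa(1+t)+tu+uG,\\
H_1&:=AaD'+t(B'S+uD)+(u+bb)AuG+BS,\\
H_2&:=AaH_1+t+tu+uG,
\end{align*}
and finally
\begin{equation}\label{defX}
X:=AaD'+t\big(Aa(1+t)+t+tu+uH_2\big)+uAuG+bbS+BS .
\end{equation}
All these polynomials belong to $\NA$, and $(X,1)=0$.

\begin{lem}\label{chain}
The following congruences hold:\\
\indent{\rm(1)} $S-G\equiv AuG$;\\
\indent{\rm(2)} $S-u\equiv B'S+uD$;\\
\indent{\rm(3)} $1+t-bbG\equiv H_1$;\\
\indent{\rm(4)} $G-1\equiv H_2$;\\
\indent{\rm(5)} $1\equiv X$.
\end{lem}

\begin{proof}
We have
$$
C-1=(1+A+ab)(A-1),\qquad u+B'-1=(1+a+ab)(A-1).
$$
Therefore
\begin{equation}\label{subdivide}
S\equiv AS\equiv CS\equiv(u+B')S.
\end{equation}

(1) This is $S\equiv AS=G+AuG$.

(2) This is $S\equiv(u+B')S=u+uD+B'S$.

(3) By (\ref{defS}), $1+t=S-Aa(1+t)-tu-uG$. Replace $S$ by $CS$, expand $C$ by (\ref{defC}) and subtract $bbG$. We get
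$$
1+t-bbG\equiv Aa(S-1-t)+t(S-u)+(u+bb)(S-G)+BS .
$$
By (1) and (2), the right-hand side is congruent to $H_1$.

(4) Since $u=a\cdot bb$, we have $AuG=Aa\cdot bbG$. So, by (1),
$$
G-1\equiv S-1-A uG=Aa(1+t-bbG)+t+tu+uG .
$$
By (3), this is congruent to $H_2$.

(5) We have $1=S-Aa(1+t)-t(1+u)-uG$. Replacing $S$ by $CS$ again, we get
$$
1\equiv Aa(S-1-t)+t(S-1-u)+u(S-G)+bbS+BS .
$$
Moreover $S-1-u=Aa(1+t)+t+tu+u(G-1)$. We conclude by (1) and (4).
\end{proof}

\begin{thm}\label{code}
The polynomial $X$ is a finite maximal code, with the following properties.\\
\indent{\rm(1)} We have $A^*=SX^*P$ for some $P\in\ZA$.\\
\indent{\rm(2)} The letter $b$ is not in $X$, and the words of $X$ beginning with $bb$ are exactly those of $bbS$.
\end{thm}

\begin{proof}
Lemma \ref{chain} (5) and (\ref{congr}) give $X*1_\Omega=1_\Omega$. So $X$ is a finite maximal code by Lemma \ref{selfsimilar}. The congruence $X\equiv1$ means that $X-1=P(A-1)S$ for some $P\in\ZA$. Comparing constant terms gives $(P,1)=1$, and (1) follows from (\ref{inverse}). Finally, the five terms of (\ref{defX}) begin with the five terms of (\ref{defC}) respectively, which proves (2).
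\end{proof}

When $q=2$, the polynomials $G$, $S$, $H_1$, $H_2$ and $X$ have $14$, $21$, $177$, $370$ and $463$ terms, and $\deg X=24$.

\section{The code $X$ is not factorizing}

A code may have several factorizations (\ref{fact}), so it is not enough to show that the polynomial $P$ above has a negative coefficient. We will prove that a factorization of $X$ by finite sets would have to use our set $S$, and then that $S$ cannot be used. The first step rests on a synchronization property.

\begin{lem}\label{sync}
Let $w$ be either the letter $b$ or a word beginning with $bb$. Then there exists $x\in X^*$ such that $wx\in X^*$.
\end{lem}

\begin{proof}
The words $1$, $ba$ and $t$ belong to $S_1$, hence to $S$. So does $ut=u\cdot a\cdot ba$ belong to $S$, being a word of $uAS_1$. By Theorem \ref{code} (2), the code $X$ contains
$$
bb,\qquad bb\,ba,\qquad bb\,aba\qquad\text{and}\qquad y:=bb\,abb\,aba .
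$$
Observe that
$$
by=(bb\,ba)(bb\,aba)\in X^*.
$$
This proves the lemma for $w=b$. Together with $bb\in X$, it also shows that $b^ky\in X^*$ for every $k\ge0$.

Now let $w=bbv$, and let $N=\deg P$, where $P$ is given by Theorem \ref{code} (1). The word $vb^N$ has a non-zero coefficient in $SX^*P$. So $vb^N=sx'p$ for some $s\in S$, $x'\in X^*$ and some word $p$ of $P$. As $|p|\le N$, we obtain $vb^k=sx'$ for some $k\ge0$. Take $x=b^ky\in X^*$. Then
$$
wx=(bbs)\,x'\,y\in X^*. \qedhere
$$
\end{proof}

\begin{prop}\label{unique}
If $P',S'\subset A^*$ are finite sets such that $A^*=S'X^*P'$, then $S'=S$.
\end{prop}

\begin{proof}
The empty word belongs to both $P'$ and $S'$. Suppose that $S'$ contains a word $w$ as in Lemma \ref{sync}, and let $x$ be given by that lemma. Then $w\cdot x\cdot1$ and $1\cdot wx\cdot1$ are two decompositions of the same word in $S'X^*P'$, which is impossible. Hence, for every word $v$, the only prefix of $bbv$ in $S'$ is the empty word.

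Using $X^*=1+XX^*$ and Theorem \ref{code} (2), we deduce that
$$
1=(S'X^*P',bbv)=(X^*P',bbv)=(P',bbv)+(SX^*P',v).
$$
In other words,
\begin{equation}\label{remainder}
A^*=SX^*P'+L,
\end{equation}
where $L:=\{v: bbv\in P'\}$ is a finite set. (Identities of this shape are a standard step in the proof of Theorem \ref{Reutenauer}; see \cite[Chapter 14]{BPR}.) Comparing constant terms, we see that $1\notin L$.

By (\ref{inverse}), $P'(1-A)S'=1-X$. So multiplying (\ref{remainder}) on the right by $(1-A)S'$ gives $S'=S+L(1-A)S'$, that is,
\begin{equation}\label{divide}
S=\big(1+L(A-1)\big)S' .
\end{equation}
It remains to show that $L$ is empty. If it is not, then $\deg L\ge1$, and (\ref{divide}) implies
$$
\deg S'=\deg S-\deg L-1\le8 .
$$

Let $\theta:\ZA\to\Z[z]$ be the ring homomorphism sending $a$ to $z$, $b$ to $1-z$ and the other letters to $0$. As $\theta(A)=1$, (\ref{divide}) and (\ref{defS}) give
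$$
\theta(S')=\theta(S)=\big(1+z(1-z)^2\big)\,\theta(S_1).
$$
The word $tu$ has length $6$ and all other words of $S_1$ are shorter. So $\theta(S_1)$ has degree $6$, and $\theta(S')$ has degree $9$. This contradicts $\deg S'\le8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Theorem \ref{code}, $X$ is a finite maximal code. Suppose that it is factorizing. By Proposition \ref{unique}, $A^*=SX^*P'$ for some finite set $P'$, and $1\in P'$. None of the non-empty prefixes $a$, $ab$, $abb$ of $u$ belongs to $S$. So $u=xp$ for some $x\in X^*$ and $p\in P'$. But $t$ and $tu$ both belong to $S$, and
$$
t\cdot x\cdot p=tu\cdot1\cdot1
$$
are two decompositions of $tu$ in $SX^*P'$. This is a contradiction.
\end{proof}

\section{Shor's code has no finite completion}

\subsection{Reduction to a cyclic group}
The following link between codes and cyclic groups is known; see Restivo, Salemi and Sportelli \cite{RSS}. We recall the short proof.

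\begin{prop}\label{reduction}
Let $Y$ be a finite maximal code with $b\in Y$. Put
\begin{align*}
I&:=\{i\ge0: a^ib^l\in Y\text{ for some }l\ge1\},\\
J&:=\{j\ge0: b^ka^j\in Y\text{ for some }k\ge1\}.
\end{align*}
Then $I\oplus J=\Z/n\Z$ for some $n\ge1$.
\end{prop}

\begin{proof}
Let $N$ be the largest length of a word of $Y$. By Proposition \ref{classical} (2), $a^{2N}$ is a factor of a word of $Y^*$. So $a^n\in Y$ for some $n$, and this $n$ is unique because $Y$ is a code.

For $h>2N$, the word $w_h:=b^{2N}a^hb^{2N}$ is a factor of a product of words of $Y$. This product has a cut in each of the two blocks $b^{2N}$. Since $b\in Y$, it follows that $w_h\in Y^*$. Its factorization has the form
$$
w_h=b\cdots b\,(b^ka^j)\,a^n\cdots a^n\,(a^ib^l)\,b\cdots b
$$
with $k,l\ge1$. Hence $h\equiv i+j\pmod n$ with $i\in I$ and $j\in J$. Conversely, every pair $(i,j)\in I\times J$ with $i+j\equiv h\pmod n$ gives a factorization of this form, and different pairs give different factorizations. So the pair is unique.
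\end{proof}

\subsection{Homogeneity along the $p$-Sylow subgroup}
Suppose that $I\oplus J=\Z/n\Z$, where $n=p^\nu m$, $p$ is a prime, $\nu\ge1$ and $p\nmid m$. Write each $x\in\Z/n\Z$ as $i(x)+j(x)$ with $i(x)\in I$ and $j(x)\in J$. The sets
$$
\Lambda_h:=\{x\in\Z/n\Z: x\equiv h \bmod m\},\qquad h\in\Z/m\Z,
$$
are the cosets of the $p$-Sylow subgroup. We call them {\em lines}.

When $m=1$, the next proposition is the first level of the $p$-homogeneity of tiles \cite{FFS,FFLS}. The alternative on a single line is a variant of the splitting of fibers of {\L}aba and Londner \cite{LL}. Its uniformity over all lines is closely related to the Coven--Meyerowitz conjecture, of which a proof has recently been given by Prajapati \cite{Pra}. We claim no priority for the proposition, and we prove it directly.

\begin{prop}\label{lines}
One of the following holds.\\
\indent{\rm(1)} On every line $j(x)$ is constant modulo $p$, and $I$ is equidistributed modulo $p$.\\
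\indent{\rm(2)} On every line $i(x)$ is constant modulo $p$, and $J$ is equidistributed modulo $p$.
\end{prop}

\begin{proof}
We first consider a single line $\Lambda_h$. Let $i+j$ and $i'+j'$ be two of its points, so that $i-i'\equiv j'-j\pmod m$. We claim that $p$ divides $i-i'$ or $j-j'$. Otherwise, choose $r\ge1$ with
$$
r\equiv1\pmod m,\qquad r(j'-j)\equiv i-i'\pmod{p^\nu}.
$$
Then $r$ is prime to $n$ and $i+rj\equiv i'+rj'\pmod n$, contrary to Lemma \ref{zeros} (1).

If $i(x)\not\equiv i(x')\pmod p$ for some $x,x'\in\Lambda_h$, the claim gives $j(x)\equiv j(x')\pmod p$. For any other $x''\in\Lambda_h$, the residue of $i(x'')$ differs from that of $i(x)$ or $i(x')$, so $j(x'')\equiv j(x)\pmod p$ as well. Thus one of $i(x)$ and $j(x)$ is constant modulo $p$ on $\Lambda_h$. Their sum takes each value modulo $p$ exactly $p^{\nu-1}$ times on $\Lambda_h$, and hence so does the other one.

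Let $K$ be the set of $h$ for which $j(x)$ is the one that is constant modulo $p$ on $\Lambda_h$. We show that $K$ is empty or equal to $\Z/m\Z$. We compute in $\mathbb{Q}[z]/(z^m-1)$, where $\sigma:=1+z+\cdots+z^{m-1}$ satisfies $F(z)\sigma=F(1)\sigma$ for every polynomial $F$. Put $I_0:=I\cap p\Z$, $J_0:=J\cap p\Z$ and
$$
U:=p^{1-\nu}I_0(z)J(z),\qquad V:=p^{1-\nu}I(z)J_0(z).
$$
The coefficient of $z^h$ in $I_0(z)J(z)$ is the number of $x\in\Lambda_h$ with $p\mid i(x)$. It equals $p^{\nu-1}$ if $h\in K$, and $0$ or $p^\nu$ if $h\notin K$. The same holds for $I(z)J_0(z)$ with the two cases exchanged. Therefore $U$ and $V$ have integer coefficients, and
$$
U\equiv K(z),\qquad V\equiv\sigma-K(z)\pmod p .
$$
Since $I(z)J(z)=p^\nu\sigma$, the product $UV$ is a rational multiple of $\sigma$, hence an integer multiple. So, in $\Fp[z]/(z^m-1)$, the element $K(z)(\sigma-K(z))$ lies in the ideal $\Fp\sigma$. Then so does $K(z)^2$, and so does
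$$
K(z)^p=\sum_{h\in K}z^{ph}.
$$
As multiplication by $p$ permutes $\Z/m\Z$, the set $K$ is empty or equal to $\Z/m\Z$.

If $K=\Z/m\Z$, then $i(x)$ is equidistributed modulo $p$ on $\Z/n\Z$. It takes each value in $I$ exactly $\Card(J)$ times, so (1) holds. If $K$ is empty, (2) holds in the same way.
\end{proof}

\subsection{Forbidden differences}

\begin{prop}\label{forbidden}
Suppose that $I\oplus J=\Z/n\Z$ and let $p$ be any prime. There are no integers $d,e$ prime to $p$ and $k,l\ge1$ such that
$$
d,\ p^le\in I-I\qquad\text{and}\qquad e,\ p^kd\in J-J .
$$
\end{prop}

\begin{proof}
Assume that such integers exist, and write $n=p^\nu m$ with $\nu\ge0$ and $p\nmid m$. Let $d=i-i'$ and $p^kd=j-j'$, where $i,i'\in I$ and $j,j'\in J$. Choose $r\ge1$ such that $rp^k\equiv1\pmod m$ and $r\equiv1\pmod p$. By Lemma \ref{zeros} (1), $I\oplus rJ=\Z/n\Z$. Moreover
$$
i+rj'\equiv i'+rj\pmod m .
$$
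Since $i\ne i'$, this rules out $\nu=0$. So $\nu\ge1$, and $i+rj'$ and $i'+rj$ lie on the same line, while $i\not\equiv i'\pmod p$. Proposition \ref{lines}, applied to $I$ and $rJ$, shows that $I$ is equidistributed modulo $p$.

Exchanging the roles of $I$ and $J$, and using $e$ and $p^le$, we find that $J$ is equidistributed modulo $p$ too. This contradicts Lemma \ref{zeros} (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{shorthm}]
Suppose that a finite maximal code contains $b$, $ba$, $ba^7$, $a^3b$ and $a^8b$. Proposition \ref{reduction} gives $I\oplus J=\Z/n\Z$ with
$$
\{0,3,8\}\subset I,\qquad\{0,1,7\}\subset J .
$$
Then $3,8\in I-I$ and $1,6\in J-J$. This is excluded by Proposition \ref{forbidden} with $p=2$, $d=3$ and $e=1$.
\end{proof}

\section{Some remarks}

\subsection{Finite and infinite words}
The series $R:=X^*P$ satisfies $SR=A^*$. So its coefficients solve the equation (\ref{EQS}) on finite words instead of infinite ones. One finds
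$$
(R,1)=(R,u)=1,\qquad (R,tu)=1-(R,u)-(R,1)=-1 .
$$
Thus the copies of $R$ placed at $t$ and at $tu$ overlap. On infinite words this does not happen, because Lemma \ref{lemg} makes $\Omega$ and $u\Omega$ disjoint. The term $Aa$ of $S_1$ is there to ensure this disjointness. The term $Aat$ allows us to subdivide $\Omega\cup t\Omega$ in Lemma \ref{chain} (3) before any subdivision of $\Omega$ itself is available.

\subsection{The tile $\Omega$ is not compact open}
By \cite{FFLS}, a set which tiles $\Qp$ by translations differs from a compact open set by a null set. This fails for our tile. Indeed, (\ref{recursion}) and the recursion for $g$ show that $u(au)^kbb\Y$ is contained in $\Omega$ for odd $k$ and is disjoint from $\Omega$ for even $k$. So every ball around the point $u\,au\,au\cdots$ meets both $\Omega$ and its complement in sets of positive measure.

\subsection{Weaker conjectures}
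The factorization conjecture would have implied that every finite maximal code becomes a prefix code after the letters of each of its words are suitably permuted. This in turn would imply the triangle conjecture for finite maximal codes (see \cite{BPR,DF22}). We do not decide either of these weaker statements. Theorem \ref{mainthm} shows that they cannot be proved by way of positive factorizations, and Theorem \ref{shorthm} shows that they cannot be disproved by completing Shor's code.

\end{document}
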